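# The bilinear Kakeya inequality in the Heisenberg group at the exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galanos proved a bilinear Kakeya inequality for Heisenberg tubes with exponent 3/4 and conjectured that the sharp exponent is 2/3. We prove the inequality with exponent 2/3 for families of comparable size, under a weaker broadness hypothesis. Our estimate for families of arbitrary sizes contains his theorem. The main step is the sharp bound $\delta^{-\varepsilon}n^{4/3}$ in the discretized form of Wolff's tangency problem.

## 1. Introduction

Let $\mathbb H$ be $\mathbb R^3$ with the product
$$(x,y,\tau)(x',y',\tau')=(x+x',\,y+y',\,\tau+\tau'+\tfrac12(xy'-x'y)).$$
Its metric is $\operatorname{dist}(q,q')=\|q^{-1}q'\|$, where $\|(x,y,\tau)\|=((x^2+y^2)^2+16\tau^2)^{1/4}$. A *horizontal line* with direction $e\in\mathbb R^2$ is a left translate of $\mathbb R(e,0)$. A *$\delta$-tube* is the $\delta$-neighbourhood of a unit horizontal segment, where $0<\delta<1$.

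Families are finite and may have repetitions. Two families $\mathcal A,\mathcal B$ are *transversal* if their members have directions $(1,\lambda_a)$ and $(\lambda_b,1)$ respectively, with $|\lambda_a|,|\lambda_b|\le 1/2$. For families of tubes $\mathcal T_1,\mathcal T_2$, put $N_j=|\mathcal T_j|$ and $f_j=\sum_{T\in\mathcal T_j}\chi_T$.

### Previous results

Galanos [G, Theorem 1.6] proved
$$\int_{\mathbb H}(f_1f_2)^p\lesssim_\varepsilon\delta^{4-\varepsilon}\big((N_1N_2)^p+N_1+N_2\big)\tag{1}$$
with $p=3/4$, for transversal families that are $(\delta,\alpha)$-broad with $\alpha\ge1/2$. This is a condition at every scale between $\delta$ and $1$. He conjectured that the sharp exponent is $2/3$ [G, Conjecture 2].

The exponent $3/4$ comes from Wolff's bound $(mn)^{3/4}+m+n$, up to $\varepsilon$-losses, for tangency rectangles between $m$ and $n$ circles or parabolas [W, PYZ]. For $m=n$ this is $n^{3/2}$, which also bounds the number of points of exact tangency [ESZ]. The conjectured exponent is $4/3$ (see [MO]). There are two recent improvements.

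- Maldague and Ortiz [MO] treat well-spaced circles. They obtain the exponent $4/3$ for $\delta\times\delta^2$ rectangles with $\delta\ge n^{-1/3}$, and $25/18$ for exact tangencies.
- Chan and Zheng [CZ] obtain $n^{13/9+\varepsilon}$ for non-overlapping lenses among arbitrary circles or parabolas. Lens bounds control tangency rectangles, as in [PYZ].

### New results

Fix $C_0>0$, and let $\mathcal T(q)$ be the family of tubes of $\mathcal T$ meeting the ball of radius $C_0\delta$ about $q$. For $K\ge1$, call $\mathcal T$ *$K$-broad* if, for every $q$, each arc of length $1/K$ contains the directions of at most $K+\frac12|\mathcal T(q)|$ members of $\mathcal T(q)$.

At the single scale $\delta$, Galanos's condition bounds this count by $O(1+K^{-\alpha}|\mathcal T(q)|)$. So his condition, with any $\alpha>0$, implies $K$-broadness for a constant $K$.

**Theorem 1.** *Let $\mathcal T_1,\mathcal T_2$ be transversal $K$-broad families of $\delta$-tubes with $N_1\le N_2$. For $2/3\le p\le3/4$,*
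$$\int_{\mathbb H}(f_1f_2)^p\lesssim_{K,C_0,\varepsilon}\delta^{4-\varepsilon}\big((N_1N_2)^p+N_1^{1/2}N_2^{5/6}+N_2\big).$$

Since $N_1^{1/2}N_2^{5/6}=\big((N_1N_2)^{3/4}\big)^{2/3}N_2^{1/3}$, this contains Galanos's theorem. It also gives (1)

- with the conjectured exponent $p=2/3$ if $N_1\sim N_2$ or $N_2\ge N_1^3$;
- with $p=\frac{3+5\gamma}{6+6\gamma}<\frac34$ if $N_2\le N_1^\gamma$ and $1\le\gamma<3$.

For $K$-broad families the exponent $2/3$ is optimal, by an example from [G]. Take the tubes of direction $(1,0)$ centred at the points $(0,i\delta,j\delta^2/4)$ of the unit ball, with $i,j\in\mathbb Z$, and the analogous tubes of direction $(0,1)$. Both families have bounded overlap, so they are $K$-broad. Here $N_j\sim\delta^{-3}$ and the left side of (1) is $\sim1$.

Theorem 1 follows from a counting theorem with no broadness or spacing hypothesis on the lines. Put
$$\Psi(m,n)=m^{1/2}n^{5/6}+m^{5/6}n^{1/2}+m+n .$$

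**Theorem 2.** *Let $\mathcal A,\mathcal B$ be transversal families of horizontal segments of length at most $R$. Let $S$ be a $\delta$-separated set. Suppose each point of $S$ is within $R\delta$ of at least $\mu\ge1$ members of $\mathcal A$ and at least $\nu\ge1$ members of $\mathcal B$. Then*
$$|S|\lesssim_{R,\varepsilon}\delta^{-\varepsilon}\,\Psi(|\mathcal A|/\mu,\ |\mathcal B|/\nu).$$

Horizontal lines correspond to parabolas, and $\delta$-balls to $\delta\times\delta^2$ rectangles (see §2). So Theorem 2 improves Wolff's bound, and $\Psi(n,n)\sim n^{4/3}$ has the conjectured exponent.

**Corollary 3.** *Any $n$ distinct circles whose centre coordinates and radii are integers of size at most $H$ have $O_\varepsilon(H^\varepsilon n^{4/3})$ points of internal tangency.*

For unequal sizes, $\Psi$ cannot be replaced by the Szemerédi–Trotter expression.

**Theorem 4.** *There is $c>0$ such that, for a sequence $\delta\to0$, there are $S,\mathcal A,\mathcal B$ as in Theorem 2, with $R=\mu=\nu=1$, $m=|\mathcal A|$ and $n=|\mathcal B|$, satisfying*
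$$|S|\gtrsim\delta^{-c}\big((mn)^{2/3}+m+n\big).$$

We do not decide (1) with $p=2/3$ when $N_1\ll N_2\ll N_1^3$, since the families in Theorem 4 are not claimed to be broad. Our bounds also depend on $\delta$ or $H$, whereas the bound in [CZ] does not.

### Method

We apply the case of parallel tubes over many short ranges of scales, as in Guth's short proof of multilinear Kakeya [Gu]. This gains only when the intersection points branch along both families at the same time. To arrange that, we move through anisotropic boxes, using multi-parameter branching functions in the spirit of Cohen, Pohoata and Zakharov [CPZ]. The motion is blocked when one family stops looking parallel inside the boxes. The key observation, Lemma 10, is that this family is then transversal to itself, which repays the whole loss.

## 2. Preliminaries and the parallel case

For $M\in GL_2(\mathbb R)$, the map $\Phi_M(z,\tau)=(Mz,\tau\det M)$ is an automorphism of $\mathbb H$. It preserves horizontal lines and is $\|M\|$-Lipschitz.

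Fix a partition of $\mathbb H$ into *tiles* by assigning each point to a nearest element of a maximal $1$-separated set. Tiles have diameter at most $2$, and a ball of radius $r\ge1$ meets $O(r^4)$ tiles.

We also use the coordinates $(x,y,w)$, where $w=xy/2-\tau$. In them, horizontality reads $dw=y\,dx$, and
$$\operatorname{dist}(q,q')\sim|x'-x|+|y'-y|+|w'-w-y(x'-x)|^{1/2}.\tag{2}$$
A polynomial $f$ of degree at most two gives the horizontal line $x\mapsto(x,f'(x),f(x))$, with direction $(1,f'')$. The horizontal lines of direction $(0,1)$ are those on which $x$ and $w$ are constant.

**Lemma 5.** *Suppose each element of a finite set $S$ is incident to at least $\mu\ge1$ members of $\mathcal A$ and at least $\nu\ge1$ members of $\mathcal B$. Then there are subfamilies of sizes $O(|\mathcal A|/\mu)$ and $O(|\mathcal B|/\nu)$ such that $\gtrsim|S|$ elements are incident to a member of each.*

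*Proof.* Keep members independently, with probabilities $1/\mu$ and $1/\nu$. Each element survives with probability at least $(1-1/e)^2>1/3$. So at least $|S|/6$ survive with probability at least $1/5$. By Markov's inequality, both subfamilies have at most $20$ times their expected size with probability at least $9/10$. ∎

We use the crossing lemma, following Székely [S]: a simple graph on $n$ vertices drawn with $X$ crossings has $O(n+n^{2/3}X^{1/3})$ edges.

**Lemma 6.** *Let $\mathcal A$ and $\mathcal B$ consist of horizontal lines of directions exactly $(1,0)$ and $(0,1)$. Let $S$ be a set of tiles, each within distance $O(1)$ of at least $\mu\ge1$ lines of $\mathcal A$ and $\nu\ge1$ lines of $\mathcal B$. Then*
$$|S|\lesssim\max(|\mathcal A|/\mu,\ |\mathcal B|/\nu)^{4/3}.$$

*Proof.* By Lemma 5, assume $\mu=\nu=1$ and $|\mathcal A|,|\mathcal B|\le n$. Write $a=\{y=y_a,\ w=y_ax+c_a\}$ and $b=\{x=x_b,\ w=w_b\}$.

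For each tile choose nearby lines $a,b$. The point $(x_b,y_a,w_b)\in b$ is within $O(1)$ of the tile, and hence of $a$. By (2), $|w_b-y_ax_b-c_a|\le C$. Keep a positive proportion of the tiles, so that these points are $L$-separated for a large constant $L$, and the integers $\lfloor y_a\rfloor$ are congruent modulo $4$. By (2):

- two tiles with the same $b$ have $|y_a-y_{a'}|>1$;
- two tiles with the same $a$ have $|x_b-x_{b'}|>2C$, so the slope between $(x_b,w_b)$ and $(x_{b'},w_{b'})$ differs from $y_a$ by less than $1$.

Perturb the planar points $(x_b,w_b)$ into general position, keeping this slope condition. Let $V_j$ be the set of planar points coming from tiles with $\lfloor y_a\rfloor=j$. Then $\sum_j|V_j|\gtrsim|S|$. The lines $a$ partition $V_j$ into at most $n_j$ $x$-monotone polygonal paths with all slopes in $(j-1,j+2)$, where $\sum_j n_j\le n$.

Among such partitions of $V_j$, choose one of least total length. Its paths do not cross, since exchanging tails at a crossing preserves the slope condition and reduces the length. Paths with different $j$ have disjoint slope ranges, so they meet at most once.

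Together the paths form a simple graph with at most $n$ vertices, at most $n^2$ crossings, and at least $\sum_j|V_j|-n$ edges. The crossing lemma gives $|S|\lesssim n^{4/3}$. ∎

## 3. Branching functions

A *configuration of depth* $r\in(0,1]\cap\mathbb Q$ consists of the following data, for each $\delta$ in a sequence tending to $0$:

- transversal families $\mathcal A,\mathcal B$ of horizontal lines;
- a nonempty set $E$ with $|E|\le\delta^{-O(1)}$;
- for each $e\in E$, a point $q_e$ and lines $a_e\in\mathcal A$, $b_e\in\mathcal B$ within $O(\delta^r)$ of $q_e$.

The points $q_e$ need not be distinct. Write $U\approx V$ for $U=\delta^{o(1)}V$. A *label* is a function on $E$, given for each $\delta$.

**Lemma 7.** *Given countably many labels, we can pass to a subsequence, and to subsets of $E$ of size $\approx|E|$, so that the following holds. For every finite tuple $X$ of the labels there is $h(X)\ge0$ such that all nonempty fibres of $X$ have size $\approx\delta^{h(X)}|E|$, uniformly in the fibre.*

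*Proof.* Enumerate the tuples as $X_1,X_2,\dots$. Fix $J$ and put $L=(2+\log_2|E|)^J$. By dyadic pigeonholing there are $w_1,\dots,w_J$ and a subset of size at least $|E|/L$ whose elements all lie in $X_i$-fibres of $E$ of size in $[w_i,2w_i)$. On this subset, $X_i$ takes at most $|E|/w_i$ values.

Repeatedly delete any $X_i$-fibre with fewer than $w_i/(2JL)$ remaining elements. At most $|E|/(2L)$ elements are deleted. Now let $J\to\infty$ so slowly that $JL\approx1$, and pass to a diagonal subsequence on which the exponents converge. ∎

Put $h(X\mid Y)=h(X,Y)-h(Y)$. Then $X$ takes $\approx\delta^{-h(X)}$ values in all, and $\approx\delta^{-h(X\mid Y)}$ values on every nonempty fibre of $Y$. In particular $h(X\mid Y,Z)\le h(X\mid Y)$.

Say that $Y$ *determines* $X$ if $h(X\mid Y)=0$. In that case, adjoining $X$ to a tuple containing $Y$ does not change $h$.

We apply Lemma 7 to the labels $e,a,b$ and to the following labels, with rational parameters. Let
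$$x_u=\lfloor\delta^{-u}x(q_e)\rfloor,\qquad y_v=\lfloor\delta^{-v}y(q_e)\rfloor .$$
Let $\alpha_s$ and $\beta_t$ be $\lambda_a$ and $\lambda_b$ rounded towards $0$ to multiples of $\delta^s$ and $\delta^t$. Put
$$\mathcal D=\{(u,v,s,t)\in[0,r]^2\times[0,1]^2:\ -t\le v-u\le s\},$$
ordered coordinatewise. For $P=(u,v,s,t)\in\mathcal D$, define
$$M_P(x,y)=\big(\delta^{-u}(x-\beta_ty),\ \delta^{-v}(y-\alpha_sx)\big),$$
$$C_P=\big(\alpha_s,\ \beta_t,\ \text{the tile containing }\Phi_{M_P}q_e\big).$$
Thus $C_P$ records two approximate directions and a $\delta^u\times\delta^v\times\delta^{u+v}$ box adapted to them. The *branching functions* are
$$F(P)=h(C_P),\qquad A(u,t)=h(x_u,\beta_t\mid a),\qquad B(v,s)=h(y_v,\alpha_s\mid b).$$
We also write these last two as $A(P)$ and $B(P)$.

**Lemma 8.**

1. *If $P\le P'$, then $C_{P'}$ determines $C_P$.*
2. *$F,A,B$ extend to nondecreasing Lipschitz functions of real parameters. The functions $A,B$ are $1$-Lipschitz in each variable.*
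3. *$(a,C_P)$ and $(a,x_u,\beta_t)$ determine each other. So do $(b,C_P)$ and $(b,y_v,\alpha_s)$.*

*Proof.* Suppose $P\le P'+(\theta,\theta,\theta,\theta)$ with $\theta\ge0$. For each $e$, the entries of $M_PM_{P'}^{-1}$ are
$$O(\delta^{u'-u}),\quad O(\delta^{v'-u+\min(t,t')}),\quad O(\delta^{u'-v+\min(s,s')}),\quad O(\delta^{v'-v}).$$
Since $P\in\mathcal D$, all four are $O(\delta^{-2\theta})$. On a fibre of $C_{P'}$, the pair $(\alpha_s,\beta_t)$ takes $O(\delta^{-2\theta})$ values. For each of these, the tile in $C_P$ takes $O(\delta^{-8\theta})$ values. Hence $h(C_P\mid C_{P'})\le10\theta$. This proves part 1 and the assertion about $F$. The assertions about $A$ and $B$ follow by subdividing intervals.

For part 3, fix $a$ and $\beta_t$. This fixes $M_P$, whose norm is $O(\delta^{-r})$. Since $s\ge v-u$, the vector
$$M_P(1,\lambda_a)=\big(\delta^{-u}(1-\beta_t\lambda_a),\ \delta^{-v}(\lambda_a-\alpha_s)\big)\tag{3}$$
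has length $\sim\delta^{-u}$. The points $q_e$ are within $O(\delta^r)$ of $a$. So for $e,e'$ with these values of $a$ and $\beta_t$,
$$1+\operatorname{dist}(\Phi_{M_P}q_e,\Phi_{M_P}q_{e'})\sim1+\delta^{-u}|x(q_e)-x(q_{e'})|.\tag{4}$$
This proves the claim for $a$. The claim for $b$ is symmetric. ∎

By part 3,
$$h(a\mid C_P)=h(a)+A(P)-F(P),\qquad h(b\mid C_P)=h(b)+B(P)-F(P).\tag{5}$$

## 4. Two inequalities for branching functions

Both lemmas hold for every configuration after applying Lemma 7. We write $\Delta$ for the increment of a function between two parameter values.

**Lemma 9.** *Let $P=(u,v,s,t)$ and $P'=(u+i,v+j,s,t)$ lie in $\mathcal D$, with $i,j\ge0$ and*
$$i+j<\min\big(s-(v-u),\ t+(v-u)\big).$$
*Then $\Delta F\ge4\min(\Delta A,\Delta B)$.*

*Proof.* By continuity, assume the parameters are rational. Fix a fibre $E_0$ of $C_P$. The map $\Phi=\Phi_{M_{P'}}$ is the same for all $e\in E_0$, and $M_{P'}=\operatorname{diag}(\delta^{-i},\delta^{-j})M_P$. So the $x$-coordinates of the points $\Phi q_e$ lie in an interval of length $O(\delta^{-i})$. Each $\Phi q_e$ is within $O(1)$ of $\Phi a_e$.

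By (3) for $P'$, the line $\Phi a$ has direction $(1,\lambda)$ with
$$|\lambda|\lesssim\delta^{s-(v+j)+(u+i)}\le\delta^{2i}.$$
For $|x|\lesssim\delta^{-i}$, in the coordinates $(x,y,\tau)$,
$$\operatorname{dist}\big((x,0,0),(x,\lambda x,0)\big)\lesssim|\lambda x|+|\lambda|^{1/2}|x|\lesssim1.$$
Hence the relevant part of $\Phi a$ is within $O(1)$ of a horizontal line of direction $(1,0)$. Likewise each $\Phi b$ may be replaced by a line of direction $(0,1)$.

The points $\Phi q_e$ occupy $\approx\delta^{-\Delta F}$ tiles. There are $\approx\delta^{-h(a\mid C_P)}$ lines $a$ in $E_0$, and $\approx\delta^{-h(a\mid C_{P'})}$ of them occur at each tile. By (5), the ratio is $\approx\delta^{-(\Delta F-\Delta A)}$. The same holds for $b$, with $B$ in place of $A$. Lemma 6 now gives
$$\Delta F\le\tfrac43\big(\Delta F-\min(\Delta A,\Delta B)\big),$$
which is the claim. ∎

Call $P=(u,v,s,t)\in\mathcal D$ *blocked* if $v-u=s<1$ and $B(v,s')>B(v,s)$ for all $s'\in(s,1]$.

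**Lemma 10.** *Let $P=(u,v,s,t)$ be blocked, and let $P_0=(u_0,u_0+s,s,t)$ with $0\le u_0<u$. Then*
$$F(P)-F(P_0)\ge4\big(A(P)-A(P_0)\big).$$

*Proof.* Put $\ell=A(P)-A(P_0)$ and $\rho=u-u_0$. It suffices to prove
$$F(P)-F(P_0)\ge4\ell-40\eta\tag{6}$$
whenever $v=u+s$, $0<\eta<\min(\rho,1-s)$ and $B(v,s+\eta)>B(v,s)$. By continuity, we may assume $u_0,u,s,t,\eta$ are rational.

*Step 1: rescaling.* Fix a fibre $E_0$ of $C_{P_0}$. On it $M=M_{P_0}$ is fixed, and $M_P=\delta^{-\rho}M$. Call the nonempty fibres of $C_P$ in $E_0$ *cells*.

There are $Z\approx\delta^{-(F(P)-F(P_0))}$ cells. In each cell, $\approx\mu:=\delta^{-h(a\mid C_P)}$ lines $a$ occur. By (5), the number of lines $a$ occurring in $E_0$ is $\approx Z\mu\delta^\ell$.

For each cell $Q$, put $q_Q=\Phi_Mq_e$ for some $e\in Q$. If $a$ occurs in $Q$, then $\Phi_Ma$ passes within $O(\delta^\rho)$ of $q_Q$. By (3), its direction is $(1,\kappa_a)$, where
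$$\kappa_a=\delta^{-s}\frac{\lambda_a-\alpha_s}{1-\beta_t\lambda_a}=O(1),\qquad|\kappa_a-\kappa_{a'}|\sim\delta^{-s}|\lambda_a-\lambda_{a'}|.$$

*Step 2: a configuration built from $\mathcal A$ alone.* By Lemma 8,
$$h(\alpha_{s+\eta}\mid C_P)\ge h(\alpha_{s+\eta}\mid C_P,b)=B(v,s+\eta)-B(v,s)>0.$$
Since $\alpha_{s+\eta}$ is a function of $a$, it follows that $h(a\mid C_P,\alpha_{s+\eta})<h(a\mid C_P)$. So in each cell, only a fraction $o(1)$ of the lines have $\kappa_a$ in any given interval of length $2\delta^\eta$.

Hence there are $\approx Z\mu^2$ triples $(Q,a,a')$ such that $a,a'$ occur in $Q$ and $|\kappa_a-\kappa_{a'}|\ge\delta^\eta$. By pigeonholing, there are $\kappa,\kappa'=O(1)$ with $|\kappa-\kappa'|\ge\delta^\eta$, and a set $E^*$ of at least $\delta^{4\eta+o(1)}Z\mu^2$ such triples, on which
$$|\kappa_a-\kappa|\le\delta^{2\eta},\qquad|\kappa_{a'}-\kappa'|\le\delta^{2\eta}.$$

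Let $M^*$ send $(1,\kappa)$ to $(1,0)$ and $(1,\kappa')$ to $(0,1)$. Then $\|M^*\|\lesssim\delta^{-\eta}$, and on $E^*$,
$$M^*(1,\kappa_a)=(1,0)+O(\delta^\eta),\qquad M^*(1,\kappa_{a'})=(0,1)+O(\delta^\eta).\tag{7}$$
Attach to $(Q,a,a')$ the point $\Phi_{M^*}q_Q$ and the lines $\Phi_{M^*M}a$ and $\Phi_{M^*M}a'$. This makes $E^*$ a configuration of depth $r^*=\rho-\eta$.

Apply Lemma 7 to it. Denote its branching functions at $(\sigma,\sigma,\eta,\eta)$ by $F^*(\sigma),A^*(\sigma),B^*(\sigma)$. By (7), its labels $\alpha_\eta,\beta_\eta$ take $O(1)$ values. It has at most $Z$ distinct points, so
$$F^*(r^*)\le F(P)-F(P_0).\tag{8}$$

*Step 3: both new families branch like $A$.* Fix a line $a$. Suppose $(Q,a,a')\in E^*$, and choose $e\in Q$ with $a_e=a$. By (3) and (7),
$$x(\Phi_{M^*}q_Q)=\phi_a(x(q_e))+O(\delta^{r^*}),\tag{9}$$
where $\phi_a$ is an affine function of slope $\sim\delta^{-u_0}$ depending only on $a$. So for $\sigma\le r^*$, intervals of length $\delta^\sigma$ in the new coordinate correspond, up to bounded covering, to intervals of length $\delta^{u_0+\sigma}$ in the old one.

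Put $g(\sigma)=A(u_0+\sigma,t)$. Since $\beta_t$ is constant on $E_0$, we obtain
$$A^*(\sigma')-A^*(\sigma)\le g(\sigma')-g(\sigma)\qquad(0\le\sigma\le\sigma'\le r^*).$$
By (9), and (4) for $P_0$, we also have $A^*(0)=0$.

The set $E^*$ contains at least $\delta^{4\eta+o(1)}Z\mu$ distinct pairs $(Q,a)$. So some line $a$ is paired with at least $\delta^{4\eta-\ell+o(1)}$ cells. By (9), and (4) for $P$, each value of the new label $x_{r^*}$ accounts for $O(\delta^{-\eta})$ of these cells. Therefore
$$A^*(r^*)\ge\ell-5\eta.$$
The same argument for $a'$ and the new $y$-coordinate shows that $B^*$ has these three properties, with the same function $g$.

*Step 4: summation.* Divide $[0,r^*]$ into intervals shorter than $\eta/2$. On each, Lemma 9 for $E^*$ gives
$$\Delta F^*\ge4\min(\Delta A^*,\Delta B^*)\ge4(\Delta A^*+\Delta B^*-\Delta g).$$
Summing, and using $g(r^*)-g(0)\le\ell$, we get $F^*(r^*)\ge4(\ell-10\eta)$. Together with (8), this proves (6). ∎

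## 5. Families of equal size

**Proposition 11.** *Let $\mathcal A,\mathcal B$ be transversal families of at most $n$ horizontal lines each. Let $S$ be a $\delta$-separated subset of a ball of radius $R$. Suppose each point of $S$ is within $R\delta$ of a line from each family. Then $|S|\lesssim_{R,\varepsilon}\delta^{-\varepsilon}n^{4/3}$.*

*Proof.* We have $|S|\lesssim\delta^{-4}$. So if the proposition fails for some $\varepsilon\in(0,1)$, there are nonempty examples with $\delta\to0$ and $|S|\ge\delta^{-\varepsilon}n^{4/3}$. Choose one line of each family at each point. This gives a configuration of depth $1$ with $E=S$, and
$$h(e)\ge\varepsilon+\tfrac43\max(h(a),h(b)).$$

Put $k=h(e)-\max(h(a),h(b))$. By separation, each of $(a,x_1)$ and $(b,y_1)$ determines $e$. Hence
$$A(1,t)\ge k,\quad B(1,s)\ge k,\quad A(0,0)=B(0,0)=0,\quad 0\le F\le h(e)\le4k-3\varepsilon.$$

Put $W(P)=4A(P)-F(P)$. Call $P\in\mathcal D$ *balanced* if $A(P)=B(P)$, and *admissible* if also $W(P)<\varepsilon$. An admissible point has $A=B<k$, and so $u,v<1$.

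**Claim.** *Above every admissible point there is an admissible point with $v-u=-t$.*

For admissible $P$, consider the balanced points $P'\ge P$ with the same last coordinate as $P$ and with $W(P')\le W(P)$. They form a nonempty compact set. Let $\widehat P=(u,v,s,t)$ maximize $u+v+s$ on it. Then $\widehat P$ is admissible. We first show:

> (∗) If $v-u>-t$, then $\widehat P$ is blocked, and $A(u',t)>A(u,t)$ for all $u'>u$.

If $A(u',t)=A(u,t)$ for some $u'>u$, we could increase $u$ slightly, staying balanced and not increasing $W$. This contradicts maximality.

Suppose next that $v-u<s$. The same reasoning gives $B(v',s)>B(v,s)$ for all $v'>v$. By the intermediate value theorem, there are arbitrarily small positive increments of $u$ and $v$ with $\Delta A=\Delta B$. By Lemma 9 they do not increase $W$, which again contradicts maximality.

So $v-u=s$, and $s<1$ because $v<1$. If $B(v,s')=B(v,s)$ for some $s'>s$, we could increase $s$ instead. Hence $\widehat P$ is blocked, which proves (∗).

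Now put $P_1=\widehat P=(u_1,v_1,s_1,t)$. If $v_1-u_1=-t$, the claim holds. Otherwise, by (∗), we can increase $u_1$ and $s_1$ by arbitrarily small positive amounts and reach a balanced point $P_2\in\mathcal D$. By continuity of $W$, we may take $P_2$ admissible. Put $P_3=\widehat{P_2}=(u_3,v_3,s_3,t)$.

Suppose $v_3-u_3>-t$. Then $P_3$ is blocked, by (∗). Put $P_0=(u_1,u_1+s_3,s_3,t)$. We have $P_0\ge P_1$ and $A(P_0)=A(P_1)$. Lemma 10 and the monotonicity of $F$ give
$$W(P_3)\le W(P_0)\le W(P_1)\le W(P).$$
This contradicts the maximality of $P_1$. So $v_3-u_3=-t$, which proves the claim.

Exchanging the roles of the two families in this argument and in Lemma 10, we find that above every admissible point there is also one with $v-u=s$.

Finally, put $\kappa=\varepsilon/8$. Then $A(0,\kappa),B(0,\kappa)\le\kappa<k$. Suppose, by symmetry, that $A(0,\kappa)\le B(0,\kappa)$. Along the path $(u,0,\kappa,\max(\kappa,u))$, $0\le u\le1$, the function $B$ is constant and $A$ reaches $k$. So the path contains a balanced point. There $W\le4\kappa<\varepsilon$, so this point is admissible.

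Starting from it, apply the claim and its mirror image alternately, indefinitely. Since $s,t\ge\kappa$ throughout, each passage between $v-u=-t$ and $v-u=s$ increases $u+v$ by at least $2\kappa$. This is impossible, because $u+v\le2$. ∎

## 6. Proof of Theorem 2

By Lemma 5, assume $\mu=\nu=1$. Each segment is near $O_R(1)$ tiles, and $\sum\Psi(m_i,n_i)\le\Psi(\sum m_i,\sum n_i)$ by Cauchy–Schwarz. So we may assume $S$ lies in one tile.

Extend the segments to lines, choose a pair $(a,b)$ for each point of $S$, and discard unused lines. Let $m,n$ be the sizes of the remaining families. By symmetry assume $m\le n$. Note that $n\le|S|\lesssim\delta^{-4}$.

For any $a,b$, the projections to the $(x,y)$-plane cross at one point. Let $q(a,b)\in a$ and $q'(a,b)\in b$ lie above it, and put
$$G(a,b)=\tau(q'(a,b))-\tau(q(a,b)).$$
By transversality, a point within $R\delta$ of both lines is within $O(\delta)$ of $q(a,b)$ and $q'(a,b)$.

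Thin $S$ by a constant factor. We obtain a bipartite graph on $\mathcal A\sqcup\mathcal B$ with $\gtrsim|S|$ edges, such that:

- every edge satisfies $|G(a,b)|<C\delta^2$;
- the points $q(a,b)$ of distinct edges are more than $L\delta$ apart.

Here $L$ is a constant that is large in terms of $C$.

**Lemma 12.** *If $|G|<C\delta^2$ on all of $\mathcal A'\times\mathcal B'$, then at most $2|\mathcal A'|+2|\mathcal B'|$ edges join $\mathcal A'$ to $\mathcal B'$.*

*Proof.* Otherwise one of these edges, $(a,b)$, is neither first nor last along $a$, and neither first nor last along $b$. Apply a left translation and a map $\Phi_M$ with $\|M^{\pm1}\|\lesssim1$, so that $a$ and $b$ project to the coordinate axes. There are then lines $a_\pm\in\mathcal A'$ and $b_\pm\in\mathcal B'$ with projections
$$y=Y_\pm+\lambda_\pm x,\qquad x=X_\pm+\lambda'_\pm y,$$
where the slopes are $O(1)$ and $\pm X_\pm,\ \pm Y_\pm\gtrsim L\delta$.

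The change in $\tau$ along the horizontal lift of a closed polygon is its signed area. So for signs $i,j$, the quadrilateral cut out by $a,b_i,a_j,b$ has signed area $O(\delta^2)$. By the shoelace formula, twice this area is
$$\frac{2X_iY_j+\lambda_jX_i^2+\lambda_i'Y_j^2}{1-\lambda_j\lambda_i'}.$$
Therefore
$$\frac2{X_iY_j}+\frac{\lambda_j}{Y_j^2}+\frac{\lambda_i'}{X_i^2}=O\Big(\frac{\delta^2}{X_i^2Y_j^2}\Big)=O\Big(\frac1{L^2|X_iY_j|}\Big).$$
Multiply by the sign $ij$ and sum over the four pairs. The slope terms cancel, leaving $\sum|X_iY_j|^{-1}\lesssim L^{-2}\sum|X_iY_j|^{-1}$. This is false for large $L$. ∎

We now use the standard device of partitioning the parameter space. The Guth–Katz theorem [GK] says that, for $n$ points in $\mathbb R^3$, some nonzero polynomial of degree at most $D$ has a zero set whose complement consists of $O(D^3)$ connected cells, each containing $O(n/D^3)$ of the points.

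Represent $b$ by $(\lambda_b,\xi_b,\tau_b)\in\mathbb R^3$, where $(\xi_b,0,\tau_b)\in b$. Fix a large constant $D$. The two conditions on our graph are open. So after a generic perturbation of $\mathcal B$, every nonzero polynomial of degree at most $D$ vanishes at only $O_D(1)$ of these points.

Partition $\mathcal B$, adding the planes $\lambda=\pm1$ as walls. On the slab $|\lambda|<1$, the function $G(a,b)-\tau_b$ is a rational function of $(\lambda_b,\xi_b)$ of bounded degree, without poles. By the Milnor–Thom bound in two variables, the two surfaces $G(a,\cdot)=\pm C\delta^2$ meet $O(D^2)$ cells of the slab.

Let $\mathcal B_i$ be the set of points in the $i$-th cell, and let $\mathcal A_i$ be the set of lines whose surfaces meet that cell. Then, for an absolute constant $C_1$,
$$|\mathcal B_i|\le C_1D^{-3}|\mathcal B|,\qquad\sum_i|\mathcal A_i|\le C_1D^2|\mathcal A|.$$
If $a\notin\mathcal A_i$ has a neighbour in $\mathcal B_i$, then $|G(a,\cdot)|<C\delta^2$ throughout the cell, by connectedness. Lemma 12 therefore shows that all but $O_D(|\mathcal A|+|\mathcal B|)$ edges lie in the subproblems $\mathcal A_i\times\mathcal B_i$.

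Put $m'=\max(m,n^{1/3})$ and $\theta=(n/m')^{1/2}$. Choose $D$ with $C_1\le D^\varepsilon$, and iterate the partition $J$ times, where $D^J\le\theta<D^{J+1}$. At every level,
$$\sum_i|\mathcal A_i|\le n^\varepsilon\theta^2m\le n^{1+\varepsilon},\qquad\sum_i|\mathcal B_i|\le n.$$
So $O(n^{1+2\varepsilon})$ edges are discarded in all. At the last level, each $|\mathcal B_i|$ is at most an integer $n_*\sim_D n^{1+\varepsilon}\theta^{-3}$. Here $n\theta^{-3}\ge1$.

Split each final $\mathcal A_i$ into $\lceil|\mathcal A_i|/n_*\rceil$ groups of size at most $n_*$. By Proposition 11, the $i$-th subproblem has $\lesssim\delta^{-\varepsilon}n_*^{1/3}(|\mathcal A_i|+|\mathcal B_i|)$ edges. Summing,
$$|S|\lesssim\delta^{-O(\varepsilon)}n^{4/3}\theta^{-1}=\delta^{-O(\varepsilon)}\max(m^{1/2}n^{5/6},\,n).$$
This proves Theorem 2. ∎

## 7. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** Write $\lessapprox$ for an inequality with a loss $C_\varepsilon\delta^{-\varepsilon}$, for every $\varepsilon>0$. Constants may depend on $K$ and $C_0$. Put $g_j(q)=|\mathcal T_j(q)|$, so that $f_j\le g_j\le N_j$. Theorem 2, applied to a maximal $\delta$-separated subset of a level set, gives
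$$|\{g_1\ge\mu,\ g_2\ge\nu\}|\lessapprox\delta^4\,\Psi(N_1/\mu,N_2/\nu)\qquad(\mu,\nu\ge1).\tag{10}$$
We claim also that
$$|\{g_j\ge\mu\}|\lessapprox\delta^4(N_j/\mu)^{4/3}\qquad(4K\le\mu\le N_j).\tag{11}$$

Divide the directions of $\mathcal T_j$ into arcs of length $1/(100K)$. Suppose $g_j(q)\ge\mu$. The most popular arc at $q$ carries $\gtrsim\mu$ tubes of $\mathcal T_j(q)$. By broadness, the concentric arc of length $1/K$ carries at most $\frac34g_j(q)$ tubes. So a second arc, whose centre is at least $1/(3K)$ away, also carries $\gtrsim\mu$ tubes.

There are $O(1)$ such pairs of arcs. For each pair, let $M$ send the two central unit vectors to $(1,0)$ and $(0,1)$. Then $\Phi_M$ makes the two subfamilies transversal, and it distorts distances by a bounded factor. Theorem 2 gives (11).

*The region where $g_1,g_2\ge4K$.* Since $\int g_j\lesssim\delta^3N_j$, the set where $g_j\le\delta^3N_j$ contributes $O(\delta^4N_j^{4/3})$ to $\int g_j^{4/3}$. Only $O(\log(2/\delta))$ dyadic levels remain, so (11) gives
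$$\int_{g_j\ge4K}g_j^{4/3}\lessapprox\delta^4N_j^{4/3}.$$
By Cauchy–Schwarz and $g_j\le N_j$, this region contributes $\lessapprox\delta^4(N_1N_2)^p$.

*The region where $1\le g_k<4K$.* Let $j$ be the other index. The contribution is
$$\lesssim\sum_{\mu\text{ dyadic}}\mu^p\,|\{g_j\ge\mu,\ g_k\ge1\}|.$$
Put $\mu_0=4K\max(1,N_j/N_k)$. For $\mu\le\mu_0$ we have $\Psi(N_j/\mu,N_k)\lesssim\mu^{-5/6}\Psi(N_1,N_2)$. Since $p\le3/4$, (10) shows that these terms total
$$\lessapprox\delta^4\Psi(N_1,N_2)\sim\delta^4\big(N_1^{1/2}N_2^{5/6}+N_2\big).$$
By (11), and since $p\ge2/3$, the terms with $\mu>\mu_0$ total
$$\lessapprox\delta^4N_j^{4/3}\mu_0^{p-4/3}\lesssim\delta^4N_j^pN_1^{4/3-p}\le\delta^4(N_1N_2)^p.$$
This proves Theorem 1. ∎

**Proof of Corollary 3.** Assume $H\ge2$. Put $\mathbf n(x)=(1-x^2,2x)/(1+x^2)$. To the circle with centre $c$ and radius $r$, associate the integer polynomial
$$f(x)=(1+x^2)(c\cdot\mathbf n(x)+r).$$
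If the circle passes through $z$ with outer normal $\mathbf n(x_0)$, then
$$f(x)-z\cdot(1-x^2,2x)=r(1+x^2)\big(1-\mathbf n(x_0)\cdot\mathbf n(x)\big)$$
has a double zero at $x_0$. So the point $(x_0,f'(x_0),f(x_0))$ depends only on $(z,x_0)$, and it determines $z$.

At most $n$ points of tangency have normal $(-1,0)$. The others give distinct intersection points of the $n$ horizontal lines $x\mapsto(x,f'(x),f(x))$. These points have rational coordinates of height $H^{O(1)}$. Two of the lines can meet only if their integer slopes $f''$ differ.

Any two distinct slopes lie in dyadic intervals $I,I'$ of equal length at least $1/24$, at distance between $10|I|$ and $24|I|$. Each line belongs to $O(\log H)$ such pairs of intervals. For each pair, let $M$ send the two central directions to the axes, scaled so that the intersection points land in the unit ball. After applying $\Phi_M$, the two subfamilies are transversal and the points are $H^{-O(1)}$-separated.

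Proposition 11 bounds the contribution of the pair by $O_\varepsilon(H^\varepsilon(n_I+n_{I'})^{4/3})$, where $n_I$ counts the lines with slope in $I$. Summing over the pairs finishes the proof. ∎

## 8. Proof of Theorem 4

The use of number fields of growing degree follows OpenAI's unit distance construction, as presented in [A+]. We need one fact, due to Hajir, Maire and Ramakrishna ([HMR]; see [A+, Proposition 2.3]):

> There is an infinite tower of totally real number fields, with bounded root discriminant, in which infinitely many rational primes split completely.

Let $Q$ be a product of $k$ distinct such primes. Let $\mathcal O$ be the ring of integers of a field of degree $d$ in the tower. Below, $C$ denotes constants independent of $k$ and $d$.

The real embeddings make $\mathcal O$ a lattice in $\mathbb R^d$ of covolume at most $C^d$. We use coordinatewise multiplication and the sup norm $|\cdot|$ on $\mathbb R^d$. Nonzero elements of $\mathcal O$ have sup norm at least $1$, so a cube of side $L\ge1$ contains at most $(2L)^d$ lattice points.

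The ring $\mathcal O/Q\mathcal O$ is a product of $kd$ fields, so it has $2^{kd}$ idempotents. By averaging, some cube $\xi+[0,Q]^d$ contains a set $X\subset\mathcal O$ with
$$|X|\ge(2^k/C)^d,\qquad Q\mid x^2-x\quad\text{for all }x\in X.$$

Let $\mathcal F$ be the set of polynomials $f(x)=a(x^2-x)/Q+bx+c$ with $a,b,c\in\mathcal O$ and
$$|a|\le Q/4,\qquad|f'(\xi)|\le Q,\qquad|f(\xi)|\le Q^2.$$
The linear map $(a,b,c)\mapsto(a,f'(\xi),f(\xi))$ of $\mathbb R^{3d}$ has determinant $1$. Averaging over translates of the half-sized box and taking differences gives
$$m:=|\mathcal F|\ge(Q^4/C)^d.$$

For $f\in\mathcal F$ and $x\in X$ we have $f(x)\in\mathcal O$ and $|f(x)|\le3Q^2$. So the number $n$ of distinct pairs $(x,f(x))$ is at most $|X|(CQ^2)^d$. Put
$$S=\{(x,f'(x),f(x)):x\in X,\ f\in\mathcal F\}.$$

We claim that $|S|=m|X|$. Suppose $f,g\in\mathcal F$ give the same point at $x_0\in X$. Then $f-g=a(x-x_0)^2/Q$, with $a\in\mathcal O$ and $|a|\le Q/2$. Comparing linear coefficients gives $Q\mid a(1-2x_0)$. Since $(1-2x_0)^2\equiv1\pmod Q$, we get $Q\mid a$, and hence $a=0$. This proves the claim.

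Consequently
$$\frac{|S|^3}{(mn)^2}\ge(2^k/C)^d,\qquad\frac{|S|}m\ge(2^k/C)^d,\qquad\frac{|S|}n\ge(Q^2/C)^d.$$
Fix $k$ so large that all three ratios are at least $2^d$.

Now use one real embedding, and regard $S$ as a subset of $\mathbb H$ in the coordinates $(x,y,w)$. The polynomials give $m$ horizontal lines with slopes at most $1/2$ in absolute value. The pairs $(x,f(x))$ give $n$ horizontal lines of direction $(0,1)$. Every point of $S$ lies on a line of each family.

For two points of $S$, the quantities $x'-x$, $y'-y$ and $w'-w-y(x'-x)$ lie in $Q^{-1}\mathcal O$ and have sup norm $O(Q^2)$. Taking field norms shows that each is either zero or at least $(CQ^3)^{-d}$ in the chosen embedding. By (2), distances in $S$ lie between $(CQ^3)^{-d}$ and $CQ$.

Dilate so that $S$ has diameter at most $1/2$ and is $\delta$-separated with $\delta=(CQ)^{-4d}$. Cut the lines to unit segments containing their points of $S$. Since $Q$ is fixed, $2^{d/3}=\delta^{-c}$ for a constant $c>0$. Letting $d\to\infty$ proves the theorem. ∎
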